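\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar{\partial}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title[The two weight problem in $L^p$ for matrix weights]
{The two weight problem for the Hilbert transform in $L^p$ with matrix weights}
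\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $1<p<\infty$ we characterize the pairs of matrix weights for which the Hilbert transform maps $L^p(V)$ into $L^p(U)$. The conditions are quadratic testing conditions over intervals, and no bump, doubling, $A_\infty$ or energy hypothesis is made. They come from a local $Tb$ theorem for matrix valued measures without common point masses. In the scalar case this proves the conjecture of Hyt\"onen and Vuorinen for such measures and for all $p$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine, for each $1<p<\infty$, which pairs of matrix weights support a two weight $L^p$ inequality for the Hilbert transform. We begin with what is known.

A matrix weight is a locally integrable function $U$ on $\R$ whose values are positive definite $n\times n$ matrices, and $\|f\|_{L^p(U)}=\|U^{\frac1p}f\|_{L^p}$. We write
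\[ Hf(x)=\mathrm{p.v.}\int\frac{f(y)}{x-y}\,dy,\qquad H_\eps f=K_\eps*f,\qquad K_\eps(s)=\frac{s}{s^2+\eps^2}. \]
The one weight problem was solved by Nazarov, Treil and Volberg \cite{NT,TV,Vo}: $H$ is bounded on $L^p(U)$ exactly when $U$ is a matrix $A_p$ weight. For two weights, Cruz-Uribe, Isralowitz and Moen gave the following sufficient condition. We refer to their paper for the Orlicz norms and the classes $B_p$, which we will not need.

\begin{theorem}[\cite{CIM}]\label{thm:cim}
Let $1<p<\infty$, and let $\Phi,\Psi$ be Young functions with $\bar\Phi\in B_p$ and $\bar\Psi\in B_{p'}$. If
\[ \sup_I\Big\|\,\|U(x)^{\frac1p}V(y)^{-\frac1p}\|_{\Phi_y,I}\Big\|_{\Psi_x,I}<\infty, \]
then every Calder\'on--Zygmund operator maps $L^p(V)$ into $L^p(U)$.
\end{theorem}

The one weight bound that they deduced from it, which extends the case $p=2$ in \cite{NPTV}, is now known to be sharp \cite{DPTV,JQWX}. But bump conditions are not necessary, even when $n=1$.

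For scalar weights and $p=2$, a necessary and sufficient condition was found by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU,La} (see also Hyt\"onen \cite{Hy}): the Poisson $A_2$ condition, together with testing on characteristic functions of intervals. When $p\neq2$ it is not enough to test on one interval at a time \cite{ALSU}. Hyt\"onen and Vuorinen \cite{HV} conjectured that the correct conditions are the $\ell^2$ valued, or quadratic, testing conditions which characterize the dyadic model operators \cite{Vu}. Sawyer and Wick proved results of this form for doubling measures \cite{SW1} and, assuming additional energy conditions, for $\frac43<p<4$ and measures without common point masses \cite{SW2}. For matrix measures, a testing theorem for dyadic model operators in $L^2$ is due to Bickel, Culiuc, Treil and Wick \cite{BCTW}.

\medskip

To state our results, we agree that intervals have the form $[a,b)$, that $c_I$ is the center of $I$, and that for a finite sequence of functions
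\[ \|(f_j)\|_{L^p}=\Big\|\Big(\sum_j|f_j|^2\Big)^{\frac12}\Big\|_{L^p}. \]
Given finitely many intervals $I_j$ (repetitions are always allowed) and vectors $e_j\in\C^n$, let
\begin{align*}
S&=\Big(\sum_j|V^{-\frac1p}e_j|^2\chi_{I_j}\Big)^{\frac12}, & f_j&=S^{p'-2}\,V^{-\frac2p}e_j\chi_{I_j},\\
S_*&=\Big(\sum_j|U^{\frac1p}e_j|^2\chi_{I_j}\Big)^{\frac12}, & g_j&=S_*^{p-2}\,U^{\frac2p}e_j\chi_{I_j},
\end{align*}
with $f_j=0$ where $S=0$ and $g_j=0$ where $S_*=0$. Our first result is the characterization.

\begin{theorem}\label{thm:matrix}
Given $1<p<\infty$, let $U,V$ be matrix weights with $V^{-\frac{p'}p}$ locally integrable. Then $H:L^p(V)\to L^p(U)$ if and only if there is a constant $C$ such that for all $\eps>0$ and all finite families $(I_j,e_j)$,
\begin{align}
\|(U^{\frac1p}H_\eps f_j)\|_{L^p}&\le C\,\|(V^{\frac1p}f_j)\|_{L^p},\label{eq:test1}\\
\|(V^{-\frac1p}H_\eps g_j)\|_{L^{p'}}&\le C\,\|(U^{-\frac1p}g_j)\|_{L^{p'}}.\label{eq:test2}
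\end{align}
The best $C$ is comparable to the norm of $H$, with constants depending only on $n$ and $p$.
\end{theorem}

\begin{remark}
When $p=2$ the factors $S$ and $S_*$ disappear, and one tests on the single functions $V^{-1}e\chi_I$ and $Ue\chi_I$. Our concern is the case $p\ne2$, where to our knowledge no necessary and sufficient real variable condition was known for general matrix weights.
\end{remark}

Our second result shows that in the scalar case characteristic functions suffice, and that the weights may be measures. Here the dual of an inequality is obtained by exchanging $(\sigma,p)$ and $(\omega,p')$.

\begin{theorem}\label{thm:scalar}
Given $1<p<\infty$, let $\sigma,\omega$ be locally finite measures on $\R$ without common point masses. The following are equivalent, all inequalities being uniform in $\eps>0$ and in the finite families of intervals $I_j$ and scalars $a_j$:
\begin{enumerate}
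\item $\|H_\eps(f\sigma)\|_{L^p(\omega)}\lesssim\|f\|_{L^p(\sigma)}$;
\item $\|(a_jH_\eps(\chi_{I_j}\sigma))\|_{L^p(\omega)}\lesssim\|(a_j\chi_{I_j})\|_{L^p(\sigma)}$, and the dual inequality holds;
\item the following inequality and its dual hold:
\[ \|(a_j\chi_{I_j}H_\eps(\chi_{I_j}\sigma))\|_{L^p(\omega)}
+\Big\|\Big(\frac{a_j\sigma(I_j)\chi_{\R\setminus I_j}}{|x-c_{I_j}|}\Big)\Big\|_{L^p(\omega)}
\lesssim\|(a_j\chi_{I_j})\|_{L^p(\sigma)}. \]
\end{enumerate}
\end{theorem}

\begin{remark}
These are the global and the local form of the Hyt\"onen--Vuorinen conjecture. In contrast with \cite{SW2}, there is no restriction on $p$, no energy condition and no weak boundedness condition. For sharp truncations, see Remark~\ref{rem:trunc}.
\end{remark}

Both theorems are special cases of a result in which the test functions can be chosen freely. Let $\sigma,\omega$ be as in Theorem~\ref{thm:scalar}, and let $A\in L^{p'}_\loc(\sigma)$ and $B\in L^p_\loc(\omega)$ be arbitrary $n\times n$ matrix functions. For compactly supported $f\in L^p(\sigma;\C^n)$ put
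\[ T_\eps f(x)=B(x)\int K_\eps(x-y)A(y)f(y)\,d\sigma(y),\qquad
\fN=\sup_{\eps>0}\|T_\eps\|_{L^p(\sigma)\to L^p(\omega)}. \]
Given $0<\kappa\le1$, let $\fT_\kappa$ be the infimum of the constants $C$ with the following property. For every finite family $(I_j,e_j)$ there exist functions $b_j$, vanishing outside $I_j$, such that
\begin{gather}
\|(b_j)\|_{L^p(\sigma)}\le1,\qquad
\Big|\sum_j\int_{I_j}\ip{b_j}{A^*e_j}\,d\sigma\Big|\ge\kappa\,\|(\chi_{I_j}A^*e_j)\|_{L^{p'}(\sigma)},\label{eq:accretive}\\
\sup_{\eps>0}\|(T_\eps b_j)\|_{L^p(\omega)}\le C.\label{eq:Tb}
\end{gather}
Define $\fT^\loc_\kappa$ in the same way, with $\chi_{I_j}T_\eps b_j$ in place of $T_\eps b_j$. The quadratic Muckenhoupt constant $\fA$ is the best constant in
\[ \|(O_{I_j}f_j)\|_{L^p(\omega)}\le\fA\,\|(f_j)\|_{L^p(\sigma)},\qquad
O_If(x)=\chi_{\R\setminus I}(x)\frac{B(x)}{x-c_I}\int_IAf\,d\sigma. \]
The dual data of $(\sigma,\omega,A,B,p)$ are $(\omega,\sigma,B^*,A^*,p')$, and their operator is $-T_\eps^*$. A tilde denotes an object formed from the dual data.

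\begin{theorem}\label{thm:main}
Given $1<p<\infty$ and $0<\kappa\le1$,
\[ \fN\approx\fT_\kappa+\widetilde\fT_\kappa\approx\fT_\kappa^\loc+\widetilde\fT_\kappa^\loc+\fA+\widetilde\fA, \]
with constants depending only on $n$, $p$ and $\kappa$.
\end{theorem}

\begin{remark}
This is a local $Tb$ theorem in the sense of Christ \cite{Ch}. A two weight local $Tb$ theorem for scalar measures and $p=2$ was proved by Sawyer, Shen and Uriarte-Tuero \cite{SSU}, with test functions controlled in a norm stronger than $L^2$. In \eqref{eq:accretive} only the $L^p$ norm appears.
\end{remark}

\begin{remark}
Since $A$ and $B$ may be degenerate, Theorem~\ref{thm:main} applies to every kernel $\sum_{i}\phi_i(x)\psi_i(y)/(x-y)$ with finitely many terms, and so to iterated commutators of $H$. On the other hand, our method uses the fact that $H$ commutes with multiplication by $x$ up to finite rank. It does not treat the general operators of Theorem~\ref{thm:cim}. We also do not know whether $S$ and $S_*$ can be replaced in $f_j$ and $g_j$ by $|V^{-\frac1p}e_j|$ and $|U^{\frac1p}e_j|$ when $n>1$.
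\end{remark}

The proof uses neither dyadic grids nor stopping times. A change of density reduces the problem to $L^2$. This device goes back to Maurey and Rubio de Francia \cite{Ma,RdF}, and Cotlar and Sadosky \cite{CS} used such a reduction in their $L^p$ versions of the Helson--Szeg\H{o} theorem. It alters the test functions, which is why we need a $Tb$ theorem in $L^2$ even to prove Theorem~\ref{thm:scalar}. In $L^2$ we replace the given local test functions by one global matrix function, obtained from the projection onto the graph of the operator. The algebra here is that of the resolvent of an integrable operator \cite{IIKS}. From this function we build an explicit subharmonic function in the upper half plane, in the spirit of the Bellman function method \cite{NT} and of Treil's proof of the reproducing kernel thesis for Hankel operators \cite{Tr}. To deal with noncommutativity we borrow the polynomial extrapolation argument of Culiuc and Treil \cite{CT}.

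Section~\ref{sec:lemmas} contains three lemmas on matrices. In Section~\ref{sec:cauchy} we prove the $L^2$ theorem with testing on Cauchy kernels, and in Section~\ref{sec:intervals} we pass to intervals. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:matrix} and~\ref{thm:scalar} in Section~\ref{sec:last}.

Constants never depend on the measures or on $A$ and $B$. We write $z=s+it$, with $\partial_1,\partial_2$ the real derivatives and $\partial,\db$ the complex ones. We will use the identity
\begin{equation}\label{eq:modulation}
sK_\eps(s)=1-\frac\eps2\int_\R e^{i\tau s}e^{-\eps|\tau|}\,d\tau .
\end{equation}
It shows that multiplying a kernel by $(x-y)K_\eps(x-y)$ at most doubles the norm of the operator.

\section{Matrix inequalities}\label{sec:lemmas}

The first lemma isolates the idea that we take from \cite{CT}.

\begin{lemma}\label{lem:interp}
Let $Z$ be an $N\times N$ matrix with spectrum in $[0,1]$, and let $l_0\in\{-1,0\}$ be such that $I+l_0Z$ is invertible. Then there are scalars $c_l$ with
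\[ (I+l_0Z)^{-1}=\sum_{l=1}^Nc_l(I+lZ)^{-1},\qquad |c_l|\le\frac{C_N}{\det(I+l_0Z)}. \]
\end{lemma}

\begin{proof}
The function $l\mapsto\det(I+lZ)(I+lZ)^{-1}$ is a polynomial of degree less than $N$. Evaluate it at $l_0$ by Lagrange interpolation at $1,\dots,N$, where $1\le\det(I+lZ)\le(N+1)^N$.
\end{proof}

Next we give a matrix form of Muckenhoupt's criterion for Hardy's inequality \cite{Mu}.

\begin{lemma}\label{lem:hardy}
For $0\le k\le K$, let $A_k$ map a Hilbert space boundedly into $\C^n$, and let $B_k$ map $\C^n$ into a Hilbert space. Put $W_k=\sum_{j\le k}A_jA_j^*$ and $V_k=\sum_{j\ge k}B_j^*B_j$. If $\|V_k^{\frac12}W_k^{\frac12}\|\le1$ for all $k$, then
\[ \sum_k\Big\|B_k\sum_{j\le k}A_jf_j\Big\|^2\le C_n\sum_k\|f_k\|^2. \]
\end{lemma}

\begin{proof}
Let $m_k=\sum_{j\le k}A_jf_j$ and fix $l\in\{1,\dots,n\}$. Define
\[ \Phi_k=\min_{g_0,\dots,g_k}\Big\{\sum_{j\le k}\|g_j\|^2+l\ip{V_km'}{m'}:\ m'=m_k-\sum_{j\le k}A_jg_j\Big\}. \]
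At the minimum $g_j=lA_j^*V_km'$, so $m'$ equals $m_k'=(I+lW_kV_k)^{-1}m_k$. If we keep these $g_j$ and add $g_{k+1}=f_{k+1}$, we get
\[ \Phi_{k+1}\le\Phi_k-l\|B_km_k'\|^2+\|f_{k+1}\|^2. \]
Also $\Phi_0\le\|f_0\|^2$ and $\Phi_K\ge l\|B_Km_K'\|^2$. Hence $\sum_k\|B_km_k'\|^2\le\sum_k\|f_k\|^2$. The spectrum of $W_kV_k$ lies in $[0,1]$. By Lemma~\ref{lem:interp} with $l_0=0$, the vector $m_k$ is a combination, with bounded coefficients, of the $n$ vectors $m_k'$ that correspond to $l=1,\dots,n$.
\end{proof}

The last lemma takes the place of the square function estimate for martingale differences adapted to an accretive function.

\begin{lemma}\label{lem:square}
Let $W,G,L$ be harmonic $N\times N$ matrix functions in the upper half plane, with $W,G>0$ and
\[ \delta W\le LG^{-1}L^*\le W \]
for some $\delta>0$. Given a harmonic $\C^N$ valued function $m$, there is a smooth function $\beta$ such that $0\le\beta\le C(N,\delta)\,m^*W^{-1}m$ and
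\[ \sum_{j=1}^2\big|W^{-\frac12}(\partial_jm-\partial_jL\,L^{-1}m)\big|^2\le\Delta\beta. \]
\end{lemma}

\begin{proof}
Let $Q>0$ be smooth, let $v$ be a harmonic vector or matrix function, and put $v_j=\partial_jv-\partial_jQ\,Q^{-1}v$. Differentiating twice gives
\begin{equation}\label{eq:laplace}
\Delta(v^*Q^{-1}v)=2\sum_jv_j^*Q^{-1}v_j-v^*Q^{-1}(\Delta Q)Q^{-1}v.
\end{equation}
Define
\[ \gamma_j=W^{-\frac12}(\partial_jL\,L^{-1}-\partial_jW\,W^{-1}),\qquad \Xi=\sum_j\gamma_j^*\gamma_j. \]
By \eqref{eq:laplace}, $\Delta(L^*W^{-1}L)=2L^*\Xi L$. The inequality $LG^{-1}L^*\le W$ is equivalent to $L^*W^{-1}L\le G$. So $Q=2G-L^*W^{-1}L$ satisfies $G\le Q\le2G$ and $-\Delta Q=2L^*\Xi L$. Put $\widehat W=LQ^{-1}L^*$. Then, using \eqref{eq:laplace} with $v=L^*$,
\[ \tfrac\delta2W\le\widehat W\le W,\qquad \Delta\widehat W\ge2\widehat W\Xi\widehat W. \]

For $l=0,\dots,N$ let $W_l=W+l(W-\widehat W)$ and $\beta_l=m^*W_l^{-1}m$. Then $0\le\beta_l\le\beta_0$, and \eqref{eq:laplace} gives
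\[ \Delta\beta_0=2\sum_j|W^{-\frac12}(\partial_jm-\partial_jW\,W^{-1}m)|^2,\qquad
\Delta\beta_l\ge2l\sum_j|\gamma_j\widehat WW_l^{-1}m|^2. \]
Now $\widehat WW_l^{-1}=(I-Z)(I+lZ)^{-1}$, where $Z=I-\widehat WW^{-1}$ has spectrum in $[0,1-\frac\delta2]$. By Lemma~\ref{lem:interp} with $l_0=-1$, at each point $I=\sum_{l=1}^Nc_l\widehat WW_l^{-1}$ with $|c_l|\le C(N,\delta)$. Therefore $\sum_j|\gamma_jm|^2\le C\sum_{l=1}^N\Delta\beta_l$. Since
\[ W^{-\frac12}(\partial_jm-\partial_jL\,L^{-1}m)=W^{-\frac12}(\partial_jm-\partial_jW\,W^{-1}m)-\gamma_jm, \]
we may take $\beta=C\sum_{l=0}^N\beta_l$.
\end{proof}

\section{Testing on Cauchy kernels}\label{sec:cauchy}

The main estimate is best stated abstractly.

\begin{proposition}\label{prop:abstract}
Let $X$ be a bounded self-adjoint operator on a Hilbert space $\Hh$, and write $r_z=(X-z)^{-1}$. Let $\A:\Hh\to\C^N$ be bounded and let $J$ be an $N\times N$ matrix. Suppose that there are $\delta>0$ and an operator $R$ such that $2R-I$ is unitary,
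\begin{gather}
RX-XR=R\A^*J\A R,\label{eq:comm}\\
\|Rr_z\A^*\xi\|^2\ge\delta\|r_z\A^*\xi\|^2\qquad(z\notin\R,\ \xi\in\C^N).\label{eq:lower}
\end{gather}
Then for all real $\eps\ne0$ and $f,g\in\Hh$,
\[ \Big|\int_\R\ip{J\A r_{s+i\eps}f}{\A r_{s+i\eps}g}\,ds\Big|\le C(N,\delta)\|f\|\|g\|. \]
\end{proposition}

\begin{proof}
Replacing $\C^N$ by the range of $\A$ and $J$ by its compression, we may assume that $\A$ is onto. The hypotheses are unchanged if we replace $(X,J)$ by $(-X,-J)$, so it is enough to treat the points $s-i\eps$ with $\eps>0$. Since $2R-I$ is unitary, $R^*R=RR^*=\re R$. In particular the hypotheses also hold for $(R^*,-J^*)$.

\emph{Step 1: the resolvent identities.} For nonreal $z$ let
\[ \ell(z)=\A r_zR\A^*,\quad \mu(z)=\A Rr_z\A^*,\quad Y=I+J\ell,\quad Y'=I+\ell J. \]
By \eqref{eq:comm}, $r_zR-Rr_z=r_zR\A^*J\A Rr_z$. Hence $Rr_z\A^*=r_zR\A^*(I-J\mu(z))$, and applying $\A$ gives $\ell-\mu=\ell J\mu$. It follows that $Y^{-1}=I-J\mu$, that $\mu Y=Y'\mu=\ell$, and that
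\begin{gather}
r_zR\A^*=Rr_z\A^*Y(z),\label{eq:global}\\
Y'(z)\big(\mu(z)-\mu(\zeta)\big)Y(\zeta)=\ell(z)-\ell(\zeta).\label{eq:diff}
\end{gather}

From now on $z=s+it$ with $t>0$, and $Y_+=Y(z)$, $Y_-=Y(\bar z)$; we define $Y'_\pm$ likewise. The operator $\varphi_z=t\,r_zr_{\bar z}=(r_z-r_{\bar z})/2i$ is positive and harmonic in $z$. So the matrix functions
\[ W=\A\varphi_z\A^*,\quad L=\A\varphi_zR\A^*,\quad M=\A R\varphi_z\A^*,\quad G=\A R^*\varphi_zR\A^* \]
are harmonic, $W>0$, and $Y_+-Y_-=2iJL$. By \eqref{eq:diff} and its limit as $\zeta\to z$,
\begin{equation}\label{eq:LM}
L=Y'_+MY_-=Y'_-MY_+,\qquad \partial L=Y'_+\,\partial M\,Y_+,\qquad \db L=Y'_-\,\db M\,Y_-.
\end{equation}

\emph{Step 2: accretivity.} Let $\V=\sqrt t\,r_{\bar z}\A^*$ and $\Lambda=\V^*R\V$. By \eqref{eq:global} and \eqref{eq:lower},
\[ W=\V^*\V,\qquad L=\Lambda Y_-,\qquad G=Y_-^*(\re\Lambda)Y_-,\qquad \re\Lambda\ge\delta W. \]
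Thus $L$ is invertible, $G>0$, and
\[ LG^{-1}L^*=\Lambda(\re\Lambda)^{-1}\Lambda^*\ge\re\Lambda\ge\delta W. \]
We also have $LG^{-1}L^*\le W$, because the block matrix with rows $(W,L)$ and $(L^*,G)$ is a Gram matrix. So Lemma~\ref{lem:square} applies to $L$. Replacing $R$ by $R^*$, we see that it also applies to $M^*$. Finally $Y_-L^{-1}=\Lambda^{-1}$, and we can repeat the argument with $\sqrt t\,r_z\A^*$ in place of $\V$. This gives
\begin{equation}\label{eq:bounded}
\|W^{\frac12}Y_\pm L^{-1}W^{\frac12}\|\le\delta^{-1}.
\end{equation}

\emph{Step 3: a Laplacian.} Consider the harmonic functions
\[ m=\A\varphi_zf,\qquad h=(\A\varphi_zg)^*,\qquad u=\ip{\varphi_zf}{f}+\ip{\varphi_zg}{g}. \]
Since $\V W^{-1}\V^*$ is an orthogonal projection, $m^*W^{-1}m+hW^{-1}h^*\le u$. Let $F=L^{-1}m$. As $LF$ is harmonic, $L\,\partial\db F=-\partial L\,\db F-\db L\,\partial F$. Using $\partial Y_-=0$ and $\db Y_-=-2iJ\db L$, we find
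\begin{gather*}
\partial(Y_-F)=Y_-\partial F,\qquad \db(Y_-F)=Y_+\db F-2iJ\db m,\\
\partial\db(Y_-F)=-Y_-L^{-1}\partial L\,\db F-Y_+L^{-1}\db L\,\partial F.
\end{gather*}
By \eqref{eq:LM}, $Y_-L^{-1}\partial L=M^{-1}\partial M\,Y_+$ and $Y_+L^{-1}\db L=M^{-1}\db M\,Y_-$. Since $h$ is harmonic, we conclude that
\begin{equation}\label{eq:identity}
\begin{split}
\partial\db(hY_-F)=-2i\,\partial h\,J\,\db m
&+(\partial h-hM^{-1}\partial M)\,Y_+L^{-1}\,(\db m-\db L\,L^{-1}m)\\
&+(\db h-hM^{-1}\db M)\,Y_-L^{-1}\,(\partial m-\partial L\,L^{-1}m).
\end{split}
\end{equation}
The first term on the right equals $\frac1{2i}\partial\db\Pi$, where $\Pi(z)=\ip{J\A r_{\bar z}f}{\A r_{\bar z}g}$. We estimate the other two by \eqref{eq:bounded} and Lemma~\ref{lem:square}, applied to $(L,m)$ and to $(M^*,h^*)$. We obtain a smooth $\beta$ with
\[ \Big|\Delta\Big(hY_-F-\frac{\Pi}{2i}\Big)\Big|\le\Delta\beta,\qquad 0\le\beta\le Cu. \]
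By \eqref{eq:bounded} we also have $|hY_-F|\le Cu$.

\emph{Step 4: the maximum principle.} For $|\lambda|=1$ the function
\[ \Psi=\re\Big(\lambda\Big(hY_-F-\frac\Pi{2i}\Big)\Big)+\beta \]
is subharmonic. Since $X$ is bounded, $u=O(t|z|^{-2})$ and $\Pi=O(|z|^{-2})$ at infinity. So $\Psi$ is majorized in $\{t>\eps\}$ by the Poisson integral of its boundary values:
\[ \pi\tau\,\Psi(i\eps+i\tau)\le\int_\R\frac{\tau^2}{s^2+\tau^2}\Psi(s+i\eps)\,ds,\qquad\tau>0. \]
Let $\tau\to\infty$ and put $E=\|f\|^2+\|g\|^2$. Since $tu\le E$, the lower limit of the left side is at least $-CE$. The right side tends to $\int\Psi(s+i\eps)\,ds$, and $\int u(s+i\eps)\,ds=\pi E$. Hence
\[ \re\Big(\frac\lambda{2i}\int_\R\Pi(s+i\eps)\,ds\Big)\le CE. \]
Choose $\lambda$ suitably and use homogeneity.
\end{proof}

We now return to the operators $T_\eps$. In the rest of this section and in the next, $p=2$ and the measures have compact support. Let $\Hh=L^2(\sigma;\C^n)\oplus L^2(\omega;\C^n)$, let $X$ be multiplication by the independent variable, and define
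\[ \Nn(f,g)=\Big(0,\,-B\int Af\,d\sigma\Big). \]
Formally, the graph of the operator with kernel $B(x)A(y)/(x-y)$ is invariant under $X+\Nn$. Working with an arbitrary invariant subspace lets us avoid any a priori assumption of boundedness.

\begin{proposition}\label{prop:cauchy}
Let $\Gamma\subset\Hh$ be a closed subspace invariant under $X+\Nn$, and let $P$ and $P^\perp$ be the orthogonal projections onto $\Gamma$ and $\Gamma^\perp$. Suppose that for all nonreal $z$ and all $e\in\C^n$,
\begin{equation}\label{eq:cauchytest}
\|P(r_zA^*e,0)\|^2\ge\delta\|r_zA^*e\|^2,\qquad \|P^\perp(0,r_zBe)\|^2\ge\delta\|r_zBe\|^2.
\end{equation}
Then the operators with kernels $B(x)A(y)/(x-y\pm i\eps)$ have norm at most $C(n,\delta)$. In particular, $\fN\le C(n,\delta)$.
\end{proposition}

\begin{proof}
Define $\A:\Hh\to\C^{2n}$ and $J$ by
\[ \A(f,g)=\Big(\int Af\,d\sigma,\int B^*g\,d\omega\Big),\qquad J(\xi,\eta)=-(\eta,\xi), \]
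so that $\A^*J\A=\Nn+\Nn^*$. Let $P_1,P_2$ be the projections onto the two summands of $\Hh$, let $D=P_1-P_2$, and put
\[ R=PP_1+P^\perp P_2=P_2+PD=P_1-P^\perp D. \]
Then $2R-I=(P-P^\perp)D$ is unitary. Since $P$ and $P^\perp$ have orthogonal ranges, \eqref{eq:cauchytest} implies \eqref{eq:lower}.

Invariance means that $P^\perp XP=-P^\perp\Nn P$. Taking adjoints and subtracting, we get $PX-XP=P^\perp\Nn P-P\Nn^*P^\perp$. As $\Nn=P_2\Nn P_1$, the three formulas for $R$ give
\[ R\Nn R=P^\perp\Nn PD,\qquad R\Nn^*R=-P\Nn^*P^\perp D. \]
Hence $RX-XR=(PX-XP)D=R(\Nn+\Nn^*)R$, which is \eqref{eq:comm}.

Apply Proposition~\ref{prop:abstract} to $(f,0)$ and $(0,g)$. By the residue theorem, the integral there has modulus
\[ 2\pi\,\Big|\iint\frac{\ip{B(x)A(y)f(y)}{g(x)}}{x-y+2i\eps}\,d\sigma(y)\,d\omega(x)\Big|, \]
and $\eps$ may have either sign. Finally, $K_\eps(s)$ is the mean of $(s\pm i\eps)^{-1}$.
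\end{proof}

\section{Testing on intervals}\label{sec:intervals}

Given $c\in\R$ and $t>0$, define
\begin{equation}\label{eq:annuli}
Q_k=[c-2^kt,c+2^kt),\qquad E_0=Q_0,\qquad E_k=Q_k\setminus Q_{k-1}\quad(k\ge1).
\end{equation}
For an integer $k_0\ge1$, let $T^\far$ be the operator whose kernel is $B(x)A(y)/(x-y)$ on $\bigcup_{|l-k|>k_0}E_l\times E_k$ and zero elsewhere.

\begin{lemma}\label{lem:far}
If the operators $\chi_{\R\setminus Q_{k+k_0}}O_{Q_k}$ and $\chi_{\R\setminus Q_{k+k_0}}\widetilde O_{Q_k}$ have norm at most $a$ for all $k\ge0$, then $\|T^\far\|\le C_na$.
\end{lemma}

\begin{proof}
By duality it suffices to treat the part where $l>k+k_0$. There
\[ \frac1{x-y}=\sum_{\nu\ge0}\frac{(y-c)^\nu}{(x-c)^{\nu+1}}. \]
The term with index $\nu$ gives the operator in Lemma~\ref{lem:hardy}, with
\[ A_kf=\int_{E_k}(y-c)^\nu Af\,d\sigma,\qquad B_k\xi=\chi_{E_{k+k_0+1}}(x-c)^{-\nu-1}B\xi. \]
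Here $\|V_k^{\frac12}W_k^{\frac12}\|$ is the norm of $(x-c)^{-\nu}\chi_{\R\setminus Q_{k+k_0}}O_{Q_k}(y-c)^\nu$, which is at most $2^{-\nu}a$. Apply that lemma and sum over $\nu$.
\end{proof}

We call $(b,b')$ an \emph{$I$-pair} if $b=0$ outside $I$ and
\[ b'(x)=B(x)\int\frac{A(y)b(y)}{x-y}\,d\sigma(y)\quad\text{for $\omega$-a.e. }x\notin\bar I. \]
We call $(g',g)$ a \emph{dual $I$-pair} if $(g,g')$ is an $I$-pair for the dual data.

\begin{proposition}\label{prop:intervals}
Let $\Gamma\subset\Hh$ be a closed subspace invariant under $X+\Nn$, and let $0<\kappa\le1$. Suppose that for every interval $I$ and every $e\in\C^n$ there are an $I$-pair $(b,b')\in\Gamma$ and a dual $I$-pair $(g',g)\in\Gamma^\perp$, both of norm at most $1$, such that
\[ \ip{b}{A^*e}\ge\kappa\|\chi_IA^*e\|,\qquad \ip{g}{Be}\ge\kappa\|\chi_IBe\|. \]
Then \eqref{eq:cauchytest} holds with $\delta=\delta(n,\kappa)>0$. In particular, $\fN\le C(n,\kappa)$.
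\end{proposition}

\begin{proof}
Fix $z=c\pm it$ and use the notation \eqref{eq:annuli}. Choose $k_0=k_0(\kappa)$ with $2^{k_0}-1\ge2/\kappa$.

We first check the hypothesis of Lemma~\ref{lem:far}. Let $O=\chi_{\R\setminus Q_{k+k_0}}O_{Q_k}$. This is a bounded operator of finite rank, and we may assume that it is not zero. Let $T_0$ have kernel $B(x)A(y)/(x-y)$ on $(\R\setminus Q_{k+k_0})\times Q_k$. The expansion in the last proof shows that $\|T_0-O\|\le\frac\kappa2\|O\|$. Take a unit vector $v$ with $O^*Ov=\|O\|^2v$. It lies in the range of $O^*$, so $v=\chi_{Q_k}A^*e$ for some $e$. For the corresponding $Q_k$-pair,
\[ \kappa\|O\|\le\|Ob\|\le\|T_0b\|+\tfrac\kappa2\|O\|\le1+\tfrac\kappa2\|O\|. \]
So $\|O\|\le2/\kappa$. The same argument applies to the dual data, and therefore $\|T^\far\|\le C(n,\kappa)$.

Now fix $e$ and let $v=r_zA^*e$. Divide each $E_k$ into at most $C(\kappa)$ intervals $I$ of length at most $\kappa2^{k-2}t$. Only finitely many of these meet the support of $\sigma$. Put $\rho_I=(c_I-z)^{-1}$. Since $|y-z|\ge2^{k-1}t$ on $E_k$,
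\[ |(y-z)^{-1}-\rho_I|\le\tfrac\kappa2|\rho_I|\qquad(y\in I). \]
Let $\alpha_I=\|\chi_IA^*e\|$, let $(b_I,b_I')$ be the $I$-pair for $e$, and define
\[ (b,b')=\sum_I\rho_I\alpha_I(b_I,b_I')\in\Gamma,\qquad \Sigma=\sum_I|\rho_I|^2\alpha_I^2. \]
Then
\[ \|v\|^2\le\tfrac94\Sigma,\qquad\|b\|^2\le\Sigma,\qquad\re\ip bv\ge\tfrac\kappa2\Sigma. \]
Let $b'_{(k)}$ be the part of the sum for $b'$ that comes from the intervals $I\subset E_k$. Then $\sum_k\|b'_{(k)}\|^2\le C\Sigma$, and on $E_l$ we have
\[ b'=T^\far b+\sum_{|k-l|\le k_0}b'_{(k)}. \]
Hence $\|b'\|^2\le C\Sigma$. If $v\neq0$, it follows that
\[ \|P(v,0)\|\ge\frac{|\ip bv|}{\|(b,b')\|}\ge c(n,\kappa)\|v\|. \]
The second inequality in \eqref{eq:cauchytest} is proved in the same way from the dual pairs.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We will use the following form of Ky Fan's minimax lemma; see \cite[Chapter~9]{DJT}.

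\begin{lemma}\label{lem:fan}
Let $\mathcal F$ be a convex cone of continuous affine real functions on a compact convex set. If each function in $\mathcal F$ is nonpositive at some point, then there is one point at which all of them are nonpositive.
\end{lemma}

We divide the proof of the theorem into three parts.

\subsection*{Necessity}
By the Marcinkiewicz--Zygmund theorem, $\|(T_\eps f_j)\|_{L^p}\lesssim\fN\|(f_j)\|_{L^p}$. Functions satisfying \eqref{eq:accretive} exist by duality, so $\fT_\kappa^\loc\le\fT_\kappa\lesssim\fN$. For $x\notin I$ and $y\in I$ we have
\[ \frac1{x-c_I}=\lim_{\eps\to0}\Big(K_\eps(x-y)-\frac{|I|}{2(x-c_I)}K_\eps(x-y)\frac{2(y-c_I)}{|I|}\Big). \]
The two fractions on the right have modulus at most $1$, and the whole expression is dominated by $|x-c_I|^{-1}$. So Fatou's lemma gives $\fA\lesssim\fN$. The dual constants are treated in the same way.

\subsection*{Sufficiency of the global conditions}
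If we restrict both measures to an interval $I_0$, the constants $\fT_\kappa$ and $\widetilde\fT_\kappa$ do not increase, since we can use the test functions of the intervals $I_j\cap I_0$. So we may assume that the measures have compact support. By duality we may assume that $p\ge2$. Multiplying $B$ by a constant, we may assume that $\fT_\kappa,\widetilde\fT_\kappa<1$. We must show that $\fN\le C$.

Let $\Omega$ be the disjoint union of $(\R,\sigma)$ and $(\R,\omega)$, so that a function on $\Omega$ is a pair of functions. Fix a free ultrafilter on the sequence $\eps=1/k$. If $b\in L^p(\sigma)$ and $\sup_\eps\|T_\eps b\|_{L^p(\omega)}<\infty$, let $Tb$ be the weak limit of $T_\eps b$ along this ultrafilter. Let $\G\subset L^p(\Omega)$ be the space of all such pairs $(b,Tb)$. In the same way, let $\G'\subset L^{p'}(\Omega)$ consist of the pairs $(-\lim T_\eps^*g,g)$. These two spaces annihilate each other. Let $\G_I$ and $\G_I'$ be the subspaces on which $b$, respectively $g$, vanishes outside $I$. They consist of $I$-pairs and of dual $I$-pairs.

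The space $\G$ is invariant under $X+\Nn$. Indeed,
\[ T_\eps(Xb)(x)=xT_\eps b(x)-B(x)\int(x-y)K_\eps(x-y)A(y)b(y)\,d\sigma(y). \]
The last integral is bounded, and it converges to $\int Ab\,d\sigma$ unless $x$ is a point mass of $\sigma$. So it converges $\omega$-almost everywhere.

If $p=2$, Proposition~\ref{prop:intervals} applies to the closure of $\G$, with $\kappa/2$ in place of $\kappa$, and we are done. Let $p>2$ and $q=(p/2)'$. For a weight $w$ on $\Omega$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\int|F|^2w\le\|w\|_{L^q}\|F\|_{L^p}^2,\qquad \|F\|_{L^{p'}}^2\le\|w\|_{L^q}\int|F|^2w^{-1}.
\end{equation}
All pairings and annihilators below refer to the unweighted integral over $\Omega$.

For an interval $I$ and a vector $e$, write $a=(\chi_IA^*e,0)$ and $a'=(0,\chi_IBe)$. The test functions in \eqref{eq:accretive} and \eqref{eq:Tb} give a sequence of elements of $\G_{I_j}$ whose norm in $L^p(\Omega;\ell^2)$ is at most $2$. Pairing it with $(a_j-\nu_j)$, and arguing likewise for the dual data, we get
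\begin{align}
\kappa\|(a_j)\|_{L^{p'}}&\le2\|(a_j-\nu_j)\|_{L^{p'}}&&\text{for all }\nu_j\in\G_{I_j}^\perp\subset L^{p'}(\Omega),\label{eq:dist1}\\
\kappa\|(a_j')\|_{L^p}&\le2\|(a_j'-\nu_j)\|_{L^p}&&\text{for all }\nu_j\in(\G_{I_j}')^\perp\subset L^p(\Omega).\label{eq:dist2}
\end{align}

Fix $\eps>0$ and $f\in L^p(\sigma)$ with $\|T_\eps f\|_{L^p(\omega)}=1$. (The operator $T_\eps$ is bounded, since $K_\eps$ is bounded and the supports are compact.) Choose $w_0>0$ on $\Omega$ with $\|w_0\|_{L^q}\le1$, such that $w_0\ge\frac12|T_\eps f|^{p-2}$ on the second copy of $\R$, and $w_0\ge c|A|^{2-p'}$ on the first copy for some $c>0$. This is possible since $(p-2)q=p$ and $(2-p')q=p'$. The last condition ensures that $\int|A|^2w_0^{-1}\,d\sigma<\infty$. We enlarge $w_0$ in two steps.

\emph{Step 1: the dual pairs.} We claim that there is $w_1\ge w_0$ with $\|w_1\|_{L^q}\le2$ such that
\begin{equation}\label{eq:w1}
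\kappa^2\int|a'|^2w_1\le8\int|a'-\nu|^2w_1\qquad\text{for all $I$, $e$ and }\nu\in(\G_I')^\perp.
\end{equation}
The admissible weights form a weakly compact convex subset of $L^q$. By Lemma~\ref{lem:fan}, it is enough to find a weight for which a given finite sum of these inequalities holds. Take $w_0$ plus the nonnegative unit vector of $L^q$ that norms $\sum_j|a_j'-\nu_j|^2\in L^{p/2}$. The required inequality then follows from \eqref{eq:holder} and \eqref{eq:dist2}.

By \eqref{eq:w1} and the Hahn--Banach theorem, for each $I$ and $e$ there is a function $\mathbf g$ that annihilates $(\G_I')^\perp$ and satisfies
\begin{equation}\label{eq:g}
\int|\mathbf g|^2w_1^{-1}\le1,\qquad \ip{\mathbf g}{a'}\ge\frac\kappa3\Big(\int|a'|^2w_1\Big)^{\frac12}.
\end{equation}
By \eqref{eq:holder}, $\mathbf g\in L^{p'}$, so $\mathbf g$ belongs to the closure of $\G_I'$ in $L^{p'}$. Hence it is a dual $I$-pair and it annihilates $\G$. Since $\mathbf g\in L^2(w_1^{-1})$, it also annihilates the closure $\overline\G$ of $\G$ in $L^2(w_1)$.

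\emph{Step 2: the direct pairs.} We claim that there is $w\ge w_1$, equal to $w_1$ on the second copy of $\R$, with $\|w\|_{L^q}\le3$, such that
\begin{equation}\label{eq:w2}
\kappa^2\int|a|^2w^{-1}\le12\int|a-\nu|^2w^{-1}\qquad\text{for all $I$, $e$ and }\nu\in\G_I^\perp\cap L^2(w_1^{-1}).
\end{equation}
We use $\theta=w_1/w$ as the variable. The admissible functions $\theta$ form a bounded convex subset of $L^\infty$. By Fatou's lemma this set is closed in $L^2$, and so it is weak-$*$ compact. Both sides of \eqref{eq:w2} are linear and weak-$*$ continuous in $\theta$, so Lemma~\ref{lem:fan} again reduces the claim to a finite sum. Let $S=(\sum_j|a_j|^2)^{\frac12}$. We may assume that $\|S\|_{L^{p'}}=1$, and we take $w=w_1+S^{2-p'}$. This weight is admissible, because $S$ vanishes on the second copy. By \eqref{eq:dist1} and \eqref{eq:holder},
\[ \kappa^2\int S^2w^{-1}\le\kappa^2\le4\|(a_j-\nu_j)\|_{L^{p'}}^2\le12\sum_j\int|a_j-\nu_j|^2w^{-1}. \]
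This proves the claim.

By \eqref{eq:w2} and the Hahn--Banach theorem, for each $I$ and $e$ there is a function $\mathbf b$ that annihilates $\G_I^\perp\cap L^2(w_1^{-1})$ and satisfies
\begin{equation}\label{eq:b}
\int|\mathbf b|^2w\le1,\qquad \ip{\mathbf b}{a}\ge\frac\kappa4\Big(\int|a|^2w^{-1}\Big)^{\frac12}.
\end{equation}
Since $w\ge w_1$, the function $\mathbf b$ belongs to the closure of $\G_I$ in $L^2(w_1)$. Hence it lies in $\overline\G$. It is an $I$-pair, because $\int|A|^2w_1^{-1}\,d\sigma<\infty$.

\emph{Step 3: conclusion.} The operator $X+\Nn$ is bounded on $L^2(w_1)$ and on $L^2(w)$. So $\Gamma_0=\overline\G\cap L^2(w)$ is a closed invariant subspace of $L^2(w)$. We apply Proposition~\ref{prop:intervals} to the square integrable matrix functions $w^{-\frac12}A$ and $w^{\frac12}B$, the subspace $\Gamma=w^{\frac12}\Gamma_0$, and the pairs $w^{\frac12}\mathbf b\in\Gamma$ and $w^{-\frac12}\mathbf g\in\Gamma^\perp$. Its hypotheses hold with $\kappa/4$, by \eqref{eq:b} and \eqref{eq:g}. Here we use that $w\ge w_1$, with equality on the support of $a'$. Therefore
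\[ \frac12\le\int|T_\eps f|^2w\,d\omega\le C\int|f|^2w\,d\sigma\le3C\|f\|_{L^p(\sigma)}^2, \]
where $C=C(n,\kappa)$. This proves that $\fN\lesssim\fT_\kappa+\widetilde\fT_\kappa$.

\subsection*{Sufficiency of the local conditions}
Let $a_0=\fA+\widetilde\fA$. Consider the operators
\begin{equation}\label{eq:halflines}
\chi_{[c,\infty)}T_\eps\chi_{(-\infty,c)},\qquad \chi_{(-\infty,c)}T_\eps\chi_{[c,\infty)}\qquad(c\in\R).
\end{equation}
We claim that $\|(T_jf_j)\|_{L^p}\lesssim a_0\|(f_j)\|_{L^p}$ for every finite sequence $T_j$ of these operators. Applying this at both endpoints of each $I_j$ gives $\fT_\kappa\le\fT_\kappa^\loc+Ca_0$. The same holds for the dual data, so the claim completes the proof.

As before, we may assume that the measures have compact support and that $p\ge2$. Suppose first that $p=2$. By duality it is enough to bound the first operator in \eqref{eq:halflines}. Use the sets \eqref{eq:annuli} with $k_0=1$ and $t$ small, and split the operator into blocks $E_l\times E_k$.

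By Lemma~\ref{lem:far} and \eqref{eq:modulation}, the sum of the blocks with $|k-l|>1$ has norm at most $Ca_0$. Next let $|k-l|\le1$ and $(k,l)\ne(0,0)$, and put $I=[c-2^kt,c)$. On this block $y\in I$, $x\notin I$ and $|K_\eps(x-y)|\le4|x-c_I|^{-1}$. Since $O_I$ has rank at most $n$, the Hilbert--Schmidt norm of the block is at most $4\sqrt n\,a_0$. These blocks lie on three diagonals, so their sum has norm at most $Ca_0$. Finally, the norm of the block $(0,0)$ tends to $0$ with $t$, because $K_\eps$ is bounded and $[c-t,c)$ decreases to the empty set. This proves the claim for $p=2$.

Now let $p>2$, and let $u\ge0$ with $\|u\|_{L^q(\omega)}\le1$. The family of all the operators $O_I$ and $(\widetilde O_I)^*$ satisfies the $\ell^2$ valued inequality with constant $a_0$. By Lemma~\ref{lem:fan}, used as in Step~1, there is $v\ge0$ with $\|v\|_{L^q(\sigma)}\le1$ such that
\[ \int|Of|^2u\,d\omega\le a_0^2\int|f|^2v\,d\sigma \]
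for every $O$ in this family and every $f\in L^p(\sigma)$. At the cost of doubling the bound for its norm, we may assume that $v>0$ and $\int|A|^2v^{-1}\,d\sigma<\infty$. The inequality then extends to $L^2(v\,d\sigma)$ by density. The case $p=2$, applied to $v^{-\frac12}A$ and $u^{\frac12}B$, gives
\[ \sum_j\int|T_jf_j|^2u\,d\omega\le Ca_0^2\sum_j\int|f_j|^2v\,d\sigma\le2Ca_0^2\|(f_j)\|_{L^p}^2. \]
Taking the supremum over $u$ proves the claim.\qed

\section{Proof of Theorems~\ref{thm:matrix} and~\ref{thm:scalar}}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Take $\sigma=\omega=dx$, $A=V^{-\frac1p}$ and $B=U^{\frac1p}$. Then $\fN$ is comparable to the norm of $H:L^p(V)\to L^p(U)$. One direction follows from \eqref{eq:modulation}. The other follows from Fatou's lemma, since compactly supported functions in $L^p(V)$ are integrable and $H_\eps f\to Hf$ almost everywhere for $f\in L^1$.

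Conditions \eqref{eq:test1} and \eqref{eq:test2} are necessary by the Marcinkiewicz--Zygmund theorem. Conversely, the functions
\[ b_j=\|S\|_{L^{p'}}^{1-p'}\,V^{\frac1p}f_j=\|S\|_{L^{p'}}^{1-p'}\,S^{p'-2}\chi_{I_j}A^*e_j \]
satisfy \eqref{eq:accretive} with $\kappa=1$. So \eqref{eq:test1} gives $\fT_1\le C$. In the same way \eqref{eq:test2} gives $\widetilde\fT_1\le C$, and we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Take $n=1$ and $A=B=1$. Let $\langle\phi\rangle_I$ be the average of $\phi$ over $I$ with respect to $\sigma$, or zero if $\sigma(I)=0$. We need Stein's inequality for intervals:
\begin{equation}\label{eq:stein}
\|(\langle\phi_j\rangle_{I_j}\chi_{I_j})\|_{L^p(\sigma)}\le C_p\|(\phi_j)\|_{L^p(\sigma)}.
\end{equation}
To see it, note that for $v\ge0$,
\[ \sum_j\int_{I_j}|\langle\phi_j\rangle_{I_j}|^2v\,d\sigma\le\sum_j\int|\phi_j|^2M_\sigma v\,d\sigma. \]
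Here $M_\sigma$ is the uncentered maximal operator. On the line it is bounded on $L^q(\sigma)$, $1<q\le\infty$, with a bound independent of $\sigma$. This gives \eqref{eq:stein} for $p\ge2$, and the case $p<2$ follows by duality, with $C_p=C_{p'}$.

Given $(I_j,e_j)$, choose $(\phi_j)$ in the unit ball of $L^p(\sigma;\ell^2)$ that norms $(e_j\chi_{I_j})$. Then $b_j=C_p^{-1}\langle\phi_j\rangle_{I_j}\chi_{I_j}$ satisfies \eqref{eq:accretive} with $\kappa=C_p^{-1}$. So (2) implies that $\fT_\kappa$ and $\widetilde\fT_\kappa$ are finite, and (3) implies that $\fT^\loc_\kappa$ and $\widetilde\fT^\loc_\kappa$ are finite. Since $O_If=O_I(\langle f\rangle_I\chi_I)$, by \eqref{eq:stein} condition (3) also implies that $\fA$ and $\widetilde\fA$ are finite. In either case Theorem~\ref{thm:main} gives (1). The converse implications follow from the proof of necessity in Section~\ref{sec:main}.
\end{proof}

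\begin{remark}\label{rem:trunc}
Theorem~\ref{thm:scalar} also holds with $K_\eps$ replaced throughout by the sharp truncation $s^{-1}\chi_{\{|s|>\eps\}}$. To construct $\G$ and $\G'$ we used only that the truncated kernel is bounded, and that its product with $s$ is uniformly bounded and tends to $1$ for $s\neq0$. The argument in Section~\ref{sec:main} then bounds both Cauchy kernels of Proposition~\ref{prop:cauchy} in $L^p$, and hence also the positive kernel $\eps/(s^2+\eps^2)$. This kernel dominates the difference between the two truncations. In the local form, the scalar operators \eqref{eq:halflines} have kernels of one sign, so letting $\eps\to0$ shows that our bound for them holds for the sharp truncation as well.
\end{remark}

\end{document}
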